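\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Vect}{\mathrm{Vect}_\omega}
\newcommand{\pt}[1]{\langle #1\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{thmx}{Theorem}
\newtheorem{definition}[proposition]{Definition}

\title{The sharp Bogomolov inequality on surfaces is not computable}
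\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Le Potier function of a polarized smooth projective surface records the infimum of the discriminants of semistable sheaves of given slope and arbitrary rank. We prove that no algorithm computes this function, even approximately. Moreover, no algorithm decides whether some multiple of a given Chern character on a surface has a non-empty moduli space of semistable sheaves. The proof realizes semistable representations of a quiver with relations as sheaves of asymptotically minimal discriminant on cyclic covers of the plane.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Geometric Invariant Theory provides projective moduli spaces for semistable sheaves and for semistable representations of quivers without oriented cycles (\cite{king}). \'Alvarez-C\'onsul and King (\cite{ack}) derived the first construction from the second by a functor from sheaves to representations. Their method was extended to multi-Gieseker semistability by Greb, Ross and Toma (\cite{grt}), and to quiver sheaves by Maslovari\'c and Sepp\"anen (\cite{ms}). All these constructions start from a fixed topological type. They leave open for which types the moduli space is non-empty.

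On a smooth complex projective surface $X$ with an ample class $H$, this question is governed by one function. For a torsion-free sheaf $E$ put
\[
\nu(E)=\frac{c_1(E)}{\rk E}\in \mathrm{NS}(X)_\Q,\qquad
\Delta(E)=\frac{\nu(E)^2}{2}-\frac{\ch_2(E)}{\rk E}.
\]
Bogomolov's inequality says that $\Delta(E)\geq0$ if $E$ is $\mu_H$-semistable. Its sharp form is the \emph{Le Potier function}
\[
\delta_H(\nu)=\inf\{\Delta(E)\mid E\text{ is $\mu_H$-semistable},\ \nu(E)=\nu\}.
\]
Other versions use Gieseker semistable sheaves or $\mu_H$-stable vector bundles, or pass to the lower semicontinuous envelope. The smallest version is the envelope $\delta_H^-$ of $\delta_H$, and the largest is the infimum over $\mu_H$-stable bundles.

Dr\'ezet and Le Potier (\cite{dlp}) solved the existence problem on $\P^2$. There are answers for abelian and K3 surfaces (cf.\ \cite{yoshioka}) and for Hirzebruch surfaces (\cite{ch}), and a closely related function describes the geometric Bridgeland stability conditions (cf.\ \cite{flz}). We show that there is no answer of this kind for arbitrary surfaces. All inputs of algorithms are defined over $\overline\Q$, and $H$, $\nu$, $c$ are rational.

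\begin{thmx}\label{T:main}
For each of the above versions of the Le Potier function, the set of quadruples $(X,H,\nu,c)$ with $\delta_H(\nu)>c$ is not recursively enumerable. In particular, no algorithm computes $\delta_H(\nu)$ to a prescribed accuracy from $(X,H,\nu)$.

Moreover, no algorithm decides, given $(X,H)$ and a Chern character $v$ of positive rank, whether the Gieseker moduli space $M_H(kv)$ is non-empty for some $k\geq1$.
\end{thmx}

Thus every sound, recursively axiomatized theory fails to prove some true inequality $\delta_H(\nu)>c$. The surface is part of the input, and we do not decide whether a single surface suffices.

Bridson and Wilton (\cite{bw}, Theorem A) proved that one cannot decide whether a finitely presented group has a nontrivial finite quotient. Theorem \ref{T:main} follows from this and the next result.

\begin{thmx}\label{T:reduction}
From a finite presentation of a perfect group $\Lambda$ one can compute a sequence of quadruples $(X_L,H_L,\nu_L,c_L)$, $L\geq L_0$, with the following properties.
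\begin{enumerate}
\item If $\Lambda$ has a nontrivial finite quotient, then every $X_L$ carries a $\mu_{H_L}$-stable vector bundle of slope $\nu_L$ and discriminant $c_L$.
\item Otherwise $\delta^-_{H_L}(\nu_L)>c_L$ for all large $L$.
\end{enumerate}
\end{thmx}

The proof runs opposite to \cite{ack}. It passes from a group to a quiver with relations (Sections \ref{S:group} and \ref{S:quiver}), then to configurations of subspaces (Section \ref{S:conf}), and then to sheaves (Section \ref{S:surf}).

Two difficulties distinguish our problem from universality theorems in fixed rank (\cite{vakil}) and from the undecidability of multilinear representability of matroids (\cite{ky}). First, moduli spaces are projective, so the usual encodings of equations acquire degenerate solutions. We exclude these by an inequality which combines King's moment map equations with Garland's method (\cite{garland}), in the form of \cite{ej}. Second, an infimum over all ranks sees approximate solutions. We therefore need a gap between exact representations of a group and approximate ones.

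We end this introduction by remarking that the model for such a gap is the theorem $\mathrm{MIP}^*=\mathrm{RE}$ (\cite{mip}), which we do not use. We need a statement about specific Steinberg groups, and prove it using the self-correction of \cite{blr} and ideas of Kun and Thom (\cite{kun}, \cite{kt}). It implies that some of these groups are not hyperlinear. We claim no priority for that consequence.

\section{Configurations of subspaces}\label{S:conf}

We first fix a language for linear algebra up to small errors. We then translate representations of quivers into systems of subspaces.

\subsection{Basic notions}

Fix a non-principal ultrafilter $\omega$ and a sequence $r=(r_n)$ of positive integers. The symbols $o$ and $O$ refer to $\omega$, and the index $n$ is usually suppressed.

Let $\Vect$ be the category of sequences of complex vector spaces of dimension $O(r)$. Its morphisms are sequences of linear maps modulo those of rank $o(r)$. This category is abelian, and its short exact sequences split. The dimension $\lim_\omega\dim V_n/r_n$ is additive and vanishes only on the zero object.

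A module $M$ over an algebra $\C Q/I$, in vector spaces or in $\Vect$, is \emph{$\theta$-semistable} if $\theta(M)=0$ and $\theta(N)\leq0$ for all submodules $N$. It is \emph{stable} if the inequality is strict for $0\neq N\neq M$.

\begin{definition}
Let $P$ be a finite acyclic directed graph with positive rational vertex weights $w_p$. A \emph{configuration} is a space $V\neq0$ with subspaces $V_p$ such that $V_p\subset V_{p'}$ for each edge $p\to p'$. Its \emph{type} is $\kappa=(\dim V_p/\dim V)_p$. Put
\[
\wt(V')=\sum_p w_p\dim(V'\cap V_p),\qquad \bar w=\sum_pw_p\kappa_p .
\]
The configuration is \emph{semistable} if $\wt(V')\leq\bar w\dim V'$ for all $V'\subset V$. It is \emph{stable} if this is strict for $0\neq V'\neq V$.
\end{definition}

\subsection{Modules as configurations}

The following construction is a weighted form of von Staudt's.

\begin{proposition}\label{P:conf}
Let $A=\C Q/I$, where $Q$ has no oriented cycles and $I$ is admissible and defined over $\Q$. Let $\theta$ be integral, and let $d\neq0$ be a dimension vector with $\theta(d)=0$. One can compute $(P,w,\kappa)$ such that:
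\begin{enumerate}
\item a $\theta$-stable module of dimension vector proportional to $d$ yields a stable configuration of type $\kappa$;
\item a semistable configuration of type $\kappa$ in $\Vect$ yields a nonzero $\theta$-semistable module in $\Vect$ of dimension vector proportional to $d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Number the vertices $1,\dots,n$ so that arrows increase the number. Write each relation as an equality of two sums of paths. Introduce \emph{symbols} for the arrows, the zero maps, the subpaths and the partial sums, using the same symbol for the two sides of a relation. The relations become a list of \emph{instructions} $c'=c+ba$, where $a:i\to j$, $b:j\to l$ and $c,c':i\to l$ are symbols.

Each vertex $p$ of $P$ has a support $I_p\subset\{1,\dots,n\}$. There are three kinds.
\begin{itemize}
\item \emph{Flags} $F_i$ of support $\{i,\dots,n\}$, with edges $F_{i+1}\to F_i$.
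\item \emph{Points} of support $\{i\}$, each with an edge to $F_i$. These are $\pt i$, a point $\pt c$ for each symbol $c$ starting at $i$ (with $\pt0=\pt i$), and a point $\pt{a,c'}$ for each instruction.
\item \emph{Lines}, one for each triple $(\pt i,\pt j,\pt c)$ with $c:i\to j$, and one for each of the triples
\[
(\pt a,\pt l,\pt{a,c'}),\quad(\pt{c'},\pt j,\pt{a,c'}),\quad(\pt c,\pt b,\pt{a,c'})
\]
of an instruction. A line receives edges from its three points, and its support is the union of theirs.
\end{itemize}
Put $\kappa_p=\sum_{i\in I_p}d_i/\sum_id_i$ and $c_0=(2|Q_1|+1)\dim A$. Choose a rational $\eta>0$ with $\eta c_0\max|\theta_i|<1$. Give all vertices weight $1$, and then increase the weights of the $\pt i$ to achieve
\[
\sum_{p:\,i\in I_p}w_p=\bar w+\eta\theta_i\qquad\text{for all }i.
\]

Call a configuration of type $\kappa$ \emph{transversal} if every point of support $\{i\}$ is a complement of $F_{i+1}$ in $F_i$, where $F_{n+1}=0$. In that case $V=\bigoplus M_i$ with $M_i=V_{\pt i}$, and each line is the direct sum of its first two points. Hence $\pt c$ is the graph of a map $c$, and $\pt{a,c'}$ is the graph of $(a,c')$. The last triple says that $c'=c+ba$. So transversal configurations are the same as modules. A submodule $N$ has $\wt(N)=\bar w\dim N+\eta\theta(N)$.

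(1) Let $V'\subset V$, and let $d'$ be its dimension vector with respect to the flag. We have $\dim(V'\cap V_p)\leq\sum_{i\in I_p}d_i'$ for all $p$. Let $\delta$ be the sum of the deficits in these inequalities over all points.

The space $N^0=\bigoplus(V'\cap M_i)$ has codimension at most $\delta$ in $V'$. For an arrow $a:i\to j$, it meets the graph of $a$ in dimension at least $d'_i-2\delta$. So $aN^0$ has dimension at most $2\delta$ modulo $N^0$. The submodule $N$ generated by $N^0$ therefore satisfies $\sum|\dim N_i-d_i'|\leq c_0\delta$, and
\[
\wt(V')-\bar w\dim V'\leq\eta\theta(d')-\delta\leq\eta\theta(N)\leq0 .
\]
Equality forces $\delta=0$, $V'=N$ and $\theta(N)=0$.

(2) It suffices to prove transversality. Otherwise choose $i$ maximal such that some point of support $\{i\}$ meets $F_{i+1}$ in an object $B\neq0$. The points with larger index make $F_{i+1}$ a module. The submodule $N$ generated by $B$ has $\dim N\leq c_0\dim B$. Hence
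\[
\wt(N)\geq\bar w\dim N+\eta\theta(N)+\dim B>\bar w\dim N,
\]
a contradiction.
\end{proof}

\section{From configurations to sheaves}\label{S:surf}

The aim of this section is the following comparison.

\begin{theorem}\label{T:surf}
From $(P,w,\kappa)$ one can compute quadruples $(X,H,\nu,c)$, depending on an integer $L\geq L_0$, such that:
\begin{enumerate}
\item a stable configuration of type $\kappa$ yields, for every $L$, a $\mu_H$-stable bundle of slope $\nu$ and discriminant $c$;
\item if $\delta_H^-(\nu)\leq c$ for infinitely many $L$, then there is a semistable configuration of type $\kappa$ in some $\Vect$.
\end{enumerate}
\end{theorem}

\subsection{Construction of the surfaces}

Let $P$ have $e$ vertices, and number its edges $1,\dots,m$. For $L>3m$ consider the plane curve
\[
\prod_{i=1}^m\big((y-ix)^e-x^{3e}\big)+G(x,y)=0,
\]
where $G$ is general of degree $eL$ with no terms of degree $\leq3em$. It is smooth away from the origin $o$. Let $f:Y\to\P^2$ be the cyclic cover of degree $e$ branched along it. Then $Y$ is normal and Gorenstein, and $f_*\Ocal_Y=\bigoplus_{j=0}^{e-1}\Ocal(-jL)$.

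Blow up $o$, and then blow up twice more in each of the $m$ tangent directions. The strict transform of the curve is smooth. It meets only the last exceptional curve in each direction, transversally in $e$ points. The exceptional curves occur in the total transform with multiplicities divisible by $e$. The normalized cover of this blow-up is therefore a resolution $\pi:X\to Y$.

Its reduced exceptional divisor $C$ has simple normal crossings. The components are curves $C_p$ for $p\in P$, curves $C_{p,i}$ meeting $C_p$, and curves $C_i'$ meeting all the $C_{p,i}$. Since $C$ is the pullback of the first exceptional curve,
\[
C\cdot C_p=-1,\qquad C\cdot C_{p,i}=C\cdot C_i'=0.
\]
The intersection numbers, the genera, and $p_g=\chi(\Ocal_Y)-\chi(\Ocal_X)$ do not depend on $L$.

The $i$-th edge $p\to p'$ defines a chain $C_p,C_{p,i},C'_i,C_{p',i},C_{p'}$. We \emph{label} $C_p$ and the three inner curves of this chain by $p$. Number the components $C_1,\dots,C_N$ so that the numbers decrease along every chain and the unlabeled curves come last.

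Put $\kappa_\sigma=\kappa_p$ if $C_\sigma$ has label $p$, and $\kappa_\sigma=0$ if it has none. Give weight $w_\sigma=1/L$ to all components except the $C_p$. Weight $C_p$ so that the curves labeled $p$ have total weight $w_p$. All weights are positive for $L\geq L_0$.

Let $h$ be the pullback of a line, and let $Z$ be the $\Q$-divisor supported on $C$ with $Z\cdot C_\sigma=-w_\sigma$. Choose a very ample $\Theta$ and a rational $0<\epsilon\leq1/L$ such that
\[
H=h-\epsilon Z\ \text{ is ample},\qquad H-\epsilon\big(\textstyle\sum w_\sigma\big)\Theta\ \text{ is big}.
\]
These choices can be made by search. Define a linear form on divisors supported on $C$ by $\ell(C_\sigma)=\chi(\Ocal_{C_\sigma}(C_1+\dots+C_\sigma))$, and put
\[
\nu=\sum\kappa_\sigma C_\sigma,\qquad c=\tfrac12\nu(\nu-K_X)-\ell(\nu).
\]
For $E$ of slope $\nu$, Riemann--Roch gives $\chi(E)/\rk E=\chi(\Ocal_X)+\ell(\nu)+c-\Delta(E)$.

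\subsection{Stability under embedding}

We use the following fact twice. If $N\subset V\otimes\Ocal$ is a subsheaf on a smooth projective curve, then
\begin{equation}\label{E:const}
h^0(N)\geq\rk N+\deg N.
\end{equation}
Indeed, the quotient is globally generated, so its $h^0$ is at most its rank plus its degree.

\begin{proof}[Proof of Theorem \ref{T:surf}(1)]
Put $V_\sigma=V_p$ if $C_\sigma$ has label $p$, and $V_\sigma=0$ otherwise. If $\sigma<\sigma'$ and the two curves meet, then $V_\sigma\supset V_{\sigma'}$. As in \cite{klyachko}, let $E\subset V\otimes\Ocal(C)$ consist of the sections whose polar part along each $C_\sigma$ lies in $V_\sigma$. This sheaf is locally a sum of line bundles. It has a filtration with quotients $V\otimes\Ocal$ and $V_\sigma\otimes\Ocal_{C_\sigma}(C_1+\dots+C_\sigma)$. So it has slope $\nu$ and discriminant $c$.

Let $F\subset E$ be saturated and $F_0=F\cap(V\otimes\Ocal)$. The class $B=-c_1(F_0)$ is nef, being generated by sections off a finite set. If $F_\sigma\subset V$ denotes the fibre of $F_0$ at a general point of $C_\sigma$, then
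\[
c_1(F)=-B+\sum\dim(F_\sigma\cap V_\sigma)\,C_\sigma .
\]
Restrict $F_0$ to a general curve in $|\Theta|$, and let $V'\subset V$ be its space of sections. By \eqref{E:const}, $V'$ has codimension at most $B\cdot\Theta$ in each fibre over this curve. Hence
\[
H\cdot c_1(F)\leq-B\cdot\big(H-\epsilon(\textstyle\sum w_\sigma)\Theta\big)+\epsilon\wt(V')\leq\epsilon\bar w\rk F .
\]
Equality forces $B\equiv0$, $\dim V'=\rk F$ and $\wt(V')=\bar w\dim V'$. Then $F$ is $0$ or $E$. Since $H\cdot\nu=\epsilon\bar w$, the bundle is stable.
\end{proof}

\subsection{Two estimates}

Let $\dim V=s$, and let $M$ be a torsion-free sheaf on $X$ identified with $V\otimes\Ocal$ off $C$. Define
\[
\df(M)=s\chi(\Ocal_X)+\ell(c_1(M))-\chi(M).
\]
For $V'\subset V$, let $M_{V'}\subset M$ be the saturated subsheaf which equals $V'\otimes\Ocal$ off $C$.

\begin{lemma}\label{L:local}
We have $\df(M)\geq0$. There are subspaces $V_p\subset V$ for which the following hold up to errors $O(\df(M))$ in dimension.
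\begin{enumerate}
\item $\dim V_p$ is the coefficient of $C_p$ in $c_1(M)$.
\item $V_p\subset V_{p'}$ for each edge $p\to p'$.
\item The coefficient of $C_p$ in $c_1(M_{V'})$ is at least $\dim(V'\cap V_p)$.
\end{enumerate}
Moreover, $-c_1(M_{V'})^2\leq-2s\ch_2(M)$.
\end{lemma}

\begin{proof}
The divisors $D_{\sigma,a}=(a-1)C+C_1+\dots+C_\sigma$, $a\in\mathbb Z$, form an increasing chain. Intersect $M$ with the sheaves $V\otimes\Ocal(D_{\sigma,a})$. The successive quotients are $N_{\sigma,a}(D_{\sigma,a})$, where $N_{\sigma,a}\subset V\otimes\Ocal_{C_\sigma}$ has some rank $k_{\sigma,a}$ and some degree $-d_{\sigma,a}\leq0$. The coefficient of $C_\sigma$ in $c_1(M)$ is $\sum_{a\geq1}k_{\sigma,a}-\sum_{a\leq0}(s-k_{\sigma,a})$. Since $\chi(\Ocal_{C_\sigma}(D_{\sigma,a}))=\ell(C_\sigma)+(a-1)C\cdot C_\sigma$, we get
\[
\df(M)=\sum_{\sigma,a}d_{\sigma,a}+\sum_{p\in P}\Big(\sum_{a\geq2}(a-1)k_{p,a}+\sum_{a\leq0}(1-a)(s-k_{p,a})\Big).
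\]
Put $V_\sigma=H^0(N_{\sigma,1})$. Then (1) follows from \eqref{E:const}.

Suppose that $C_\sigma$ and $C_{\sigma'}$ meet at $z$, with $\sigma<\sigma'$. Near $z$, a vector $v\in V_{\sigma'}$ lifts to a section of $M\cap(V\otimes\Ocal(D_{\sigma',1}))$. Restricting this section to $C_\sigma$ shows that $v$ lies in the fibre at $z$ of the saturation of $N_{\sigma,1}$. That fibre contains $V_\sigma$ with codimension at most $d_{\sigma,1}$. Following the chain of an edge gives (2).

At the generic point of $C_p$, the lattice $M+V\otimes\Ocal$ contains $V_p\otimes\Ocal(C_p)$, and $M$ has colength at most $\df(M)$ in it. This gives (3).

Finally, a complete flag through $V'$ filters $M$ by sheaves of rank one, whose first Chern classes $D_i$ are supported on $C$. Thus $2\ch_2(M)\leq\sum D_i^2$. The last claim follows from negative definiteness and the Cauchy--Schwarz inequality.
\end{proof}

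For a vector bundle $U$ on $\P^2$, let $x_1\geq x_2\geq\cdots$ be its Harder--Narasimhan slopes, repeated according to rank. Put $\disc(U)=\sum x_i^2-2\ch_2(U)$. By Bogomolov's inequality, each Harder--Narasimhan factor contributes a nonnegative term. The next lemma is a variant of the restriction estimates of \cite{langer}.

\begin{lemma}\label{L:lines}
If $t_1\geq t_2\geq\cdots$ is the splitting type of $U$ on a general line through $o$, then $\sum(t_i-x_i)^2\leq\disc(U)$.
\end{lemma}

\begin{proof}
On the blow-up of $o$, the pullback of $U$ has a filtration with torsion-free quotients $G_t$ which restrict to sums of $\Ocal(t)$ on the general ruling. Pushing forward to $\P^1$ gives $\chi(G_t(-(t+1)h))\leq0$, that is,
\[
\chi(G_t(-h))\leq t\,h\cdot c_1(G_t)-\tfrac12t(t-1)\rk G_t .
\]
Summation by parts gives $\sum_tt\,h\cdot c_1(G_t)\leq\sum t_ix_i$. Now sum over $t$ and use $\chi(U(-1))=\ch_2(U)+\frac12\sum t_i$.
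\end{proof}

\subsection{Sheaves of small discriminant}

\begin{proof}[Proof of Theorem \ref{T:surf}(2)]
For a sequence $L\to\infty$, choose $\mu_H$-semistable sheaves $E$ of rank $r$ with
\[
\chi(E)\geq r\big(\chi(\Ocal_X)+\ell(\nu)\big)-o(r).
\]
We take their slopes so close to $\nu$ that
\[
L\,h\cdot\nu(E)\to0,\qquad (\nu(E)-\nu)\cdot C_\sigma\to0,\qquad H\cdot\nu(E)/\epsilon\to\bar w .
\]
Then $\ch_2(E)\geq-O(r)$. Passing to double duals, we assume that $E$ is locally free. Put $F=(\pi_*E)^{\vee\vee}$.

\emph{Step 1: $E$ is nearly $h$-semistable.} Write the total slopes of the $h$-Harder--Narasimhan factors, repeated according to rank, as $y_ih+\zeta_i$ with $\zeta_i\cdot h=0$. Put $|\zeta|^2=-\zeta^2$. Bogomolov's inequality holds for the nef and big class $h$ (\cite{langer}, Theorem 3.2), so $\sum|\zeta_i|^2\leq e\sum y_i^2+O(r)$. Semistability and summation by parts give
\[
\sum y_i\big(ey_i-\epsilon Z\cdot\zeta_i-H\cdot\nu(E)\big)\leq0 .
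\]
By Cauchy--Schwarz, $\sum y_i^2=O(\epsilon^2r)$, and so $\sum|y_i|=o(r)$.

\emph{Step 2: the direct image.} Let $x_i$ be the slopes of the bundle $f_*F$. The scheme $Y\times_{\P^2}Y$ is the union of the graphs of the deck transformations. Hence, off the singular point, $f^*f_*F$ is filtered by conjugates of $F(-jLh)$ for $0\leq j<e$. The quotient for $j=0$ is the evaluation map to $F$.

So $(x_i)$ is majorized by the list $(z_i)$ of all numbers $y_k-jL$. Equivalently, the two lists have the same sum and
\[
g(\tau)=\sum(z_i-\tau)_+-\sum(x_i-\tau)_+\geq0\qquad(\tau\in\mathbb R).
\]
We have $2\int g=\sum z_i^2-\sum x_i^2$. Applying Riemann--Roch to $f_*F$ and $f_*\Ocal_Y$ yields
\begin{equation}\label{E:main}
\disc(f_*F)+2\int g=2\big(r\chi(\Ocal_Y)-\chi(F)\big)+o(r).
\end{equation}
The right side is $O(r)$, because $\chi(F)\geq\chi(E)$ and $p_g$ is fixed.

On $[-L,0]$ we have $\sum(z_i-\tau)_+=-r\tau+o(r)$, so there $g$ is within $o(r)$ of a concave function. A nonnegative concave function on an interval of length $L$ is at most $2/L$ times its integral. Therefore
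\[
\sum(x_i-\tau)_+=-r\tau+o(r)\qquad(\tau=0,-1,-2).
\]
Let $U\subset f_*F$ be the Harder--Narasimhan term with slopes $>-1$. These three equalities show that $\rk U=r+o(r)$ and that the slopes of $U$ satisfy $\sum|x_i|=o(r)$. They also satisfy $\sum x_i^2=o(r)$, since $\sum(x_i)_+^2\leq\sum(z_i)_+^2$. Moreover $\disc(U)=O(r)$.

If the kernel of $f^*U\to F$ has rank $k$, the above filtration gives $\deg U\leq-Lk+o(r)$. Hence $k=o(r)$.

\emph{Step 3: $F$ is nearly free at the singular point.} Serre duality gives $\chi(F^\vee)=\chi(F)+o(r)$. So Step 2 also yields a bundle $U'\subset f_*(F^\vee)$. By slopes, the pairing $U\otimes U'\to f_*\Ocal_Y$ takes values in $\Ocal$. It defines a map $\beta:U\to U'^\vee$ of generic rank $r-o(r)$.

Restrict $\beta$ to a general line through $o$. By Lemma \ref{L:lines}, both splitting types have $\sum t_i^2=O(r)$. The kernel has rank $o(r)$, so its degree is at most $o(r)$ by Cauchy--Schwarz. Likewise, the torsion-free part of the cokernel has degree at least $-o(r)$. Thus the torsion of the cokernel has length $o(r)$, and $\beta$ has rank $r-o(r)$ at $o$.

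Near the singular point we obtain a splitting
\begin{equation}\label{E:split}
F=(V\otimes\Ocal)\oplus F',\qquad\rk F'=o(r).
\end{equation}

\emph{Step 4: a better bound for $\chi(F)$.} Any splitting \eqref{E:split} gives an exact sequence $0\to M\to E\to E'\to0$ near $C$, with $E'$ torsion-free and $M$ as in Lemma \ref{L:local}. For torsion-free $G$ near $C$ put
\[
\lambda(G)=\operatorname{length}\big((\pi_*G)^{\vee\vee}/\pi_*G\big)+\operatorname{length}R^1\pi_*G .
\]
Since the double duals form an exact sequence, $\lambda(E)=\lambda(M)+\lambda(E')$. Also
\[
\lambda(M)=p_g\dim V-\ell(c_1(M))+\df(M).
\]
Let $\gamma$ be the $\Q$-divisor supported on $C$ which has the same degrees on all $C_\sigma$ as $E'$. Then $\gamma=r\nu-c_1(M)+o(r)$. For a divisor $D$ supported on $C$, the inequality $\lambda(E'(D))\geq0$ reads
\[
\lambda(E')\geq D\cdot\gamma+\tfrac12D(D-K_X)\rk E'.
\]
We can choose $D$ in a fixed finite set so that $D\cdot\gamma\geq|\gamma|-\ell(\gamma)$. As $\chi(F)=\chi(E)+\lambda(E)$, this gives
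\[
\chi(F)\geq r\chi(\Ocal_Y)+\df(M)+|\gamma|-o(r).
\]
By \eqref{E:main} and its analogue for $F^\vee$, the numbers $\df(M)$, $|\gamma|$, $\disc(U)$ and $\disc(U')$ are all $o(r)$.

\emph{Step 5: the configuration.} Now $h^0(U)\geq\chi(U)\geq r-o(r)$, and Lemma \ref{L:lines} gives $\sum t_i^2=o(r)$. Filtering by the order of vanishing along the line shows that the sections vanishing at $o$ form a space of dimension $O(\sum t_i^2)$. So global sections span the fibre of $U$ at $o$ up to codimension $o(r)$. The same holds for $U'$.

The pairing $H^0(U)\times H^0(U')\to\C$ thus has rank $r-o(r)$. Consequently there is a \emph{global} splitting \eqref{E:split}. Apply Step 4 to it, so that $M$ is a subsheaf of $E$.

Lemma \ref{L:local} gives a configuration of type $\kappa$ in $\Vect$. It also shows that all coefficients of $c_1(M_{V'})$ are $O(r)$. The components other than the $C_p$ have weight $1/L$, so
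\[
\wt(V')-o(r)\leq H\cdot c_1(M_{V'})/\epsilon\leq\bar w\dim V'+o(r)
\]
uniformly in $V'$. The configuration is semistable.
\end{proof}

\section{Steinberg groups}\label{S:group}

We attach to $\Lambda$ a group which has either a nontrivial finite-dimensional representation or no nontrivial approximate one.

\subsection{The groups}

The group $\St_n(R)$ has generators $x_{ij}(r)$, for $i\neq j$, additive in $r\in R$. Its other relations are $[x_{ij}(r),x_{jk}(s)]=x_{ik}(rs)$ for $i\neq k$, and $[x_{ij}(r),x_{kl}(s)]=1$ for $j\neq k$, $i\neq l$. We use the following results.
\begin{itemize}
\item If $R$ is finitely presented and $n\geq4$, then $\St_n(R)$ is finitely presented (\cite{km}).
\item If $R$ is finitely generated and $n\geq3$, then $\St_n(R)$ has property (T) (\cite{ej}).
\item We have $\St_5(\F_2)=\SL_5(\F_2)$. For a unit $u$, the standard lift $h_{ij}(u)$ of $\mathrm{diag}(u,u^{-1})$ conjugates the generators as this matrix does (\cite{milnor}, \S9).
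\end{itemize}

Put $b=2\cdot16^{146}$, and fix a power $q$ of $2$ with $\sqrt q\geq16b^2$. Let $R_0=\F_q\langle z_1,z_2,z_3\rangle$. Let $W\subset\Mat_3(R_0)$ consist of the matrices with entries in the span of $1,z_1,z_2,z_3$. Using blocks of size three, define subgroups of $\St_9(R_0)$ by
\[
K_1=X_{12}(W),\qquad K_2=X_{23}(\F_q\cdot1),\qquad K_3=X_{31}(\F_q\cdot1).
\]
Here $X_{ab}(B)$ is the product of the generators given by the entries of $B$ in block $(a,b)$. These elements again satisfy the Steinberg relations. Since $W$ contains $1$ and generates $\Mat_3(R_0)$, the $K_i$ generate $\St_9(R_0)$. Each $G_{ij}=\langle K_i,K_j\rangle$ is two-step nilpotent of order at most $q^{73}$.

An \emph{approximate representation} of a group is a homomorphism to the unitary group of a tracial ultraproduct $\M=\prod_\omega\Mat_{r_n}(\C)$. We write $\tau$ for the normalized trace.

\begin{proposition}\label{P:group}
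From a finite presentation of a perfect group $\Lambda$ one can compute a quotient $\Gamma$ of $\St_9(R_0)$, given by finitely many relators in $K_1*K_2*K_3$, such that:
\begin{enumerate}
\item if $\Lambda$ has a nontrivial finite quotient, then $\Gamma$ has an irreducible finite-dimensional representation which is free over each $K_i$;
\item otherwise every approximate representation of $\Gamma$ is trivial.
\end{enumerate}
\end{proposition}

To define $\Gamma$, let $g_a$ be the generators of $\Lambda$, and put
\[
R'=\F_q[\Lambda]\langle y_a\rangle\big/\big(1-\textstyle\sum_a(g_a-1)y_a\big).
\]
Choose $n\geq3$ generators of $R'$, and let $R=\Mat_n(R')$. It is a quotient of $R_0$ by finitely many computable relations. Here $z_1$ maps to the cyclic permutation matrix, $z_2$ to $E_{11}$, and $z_3$ to $z_1^2$ plus the diagonal matrix of generators. The elements $1,z_1,z_2,z_3$ stay linearly independent in every nonzero quotient of $R$.

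Let $J=\{5,\dots,9\}$. Since $g_a$ is a product of commutators, there is a product $d_a$ of elements $h_{jk}(u)$, with $j,k\in J$, which lifts the scalar matrix $g_a$ on $J$. Let $\Gamma$ be $\St_9(R)$ modulo the relators of $\Lambda$ evaluated at the $d_a$. Its presentation is computable from one fixed presentation of $\St_9(R_0)$.

\begin{proof}[Proof of Proposition \ref{P:group}(1)]
A nontrivial finite perfect group has a nontrivial simple module $V$ over $\F_q$. Then $V=\sum(g_a-1)V$, so $V$ extends to an $R'$-module. Hence $R$ maps onto a matrix algebra over a finite field $\F$, and $\Gamma$ maps onto some $\SL_k(\F)$. The $K_i$ embed as $2$-subgroups. The Steinberg representation of $\SL_k(\F)$ is irreducible and free over every $2$-subgroup.
\end{proof}

\subsection{Approximate representations}

Assume now that $\Lambda$ has no nontrivial finite quotient. Then $R$ has no nonzero finite module. In a unitary representation, let $e_{ij}$ be the projection onto the vectors fixed by $x_{ij}(R)$.

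\begin{lemma}\label{L:commute}
The projections $e_{ij}$ and $e_{kl}$ commute unless $(k,l)=(j,i)$.
\end{lemma}

\begin{proof}
Only the pair $e_{ij},e_{jk}$ needs an argument. The two subgroups commute on the image of $e_{ik}$. So let $e_{ij}\xi=\xi$ and $e_{ik}\xi=0$. We show that $e_{jk}\xi=0$.

The spectral measure $\mu$ of $\xi$ for $x_{ik}(R)$ is carried by the nontrivial characters $\lambda$ of $R$. For all $r,s\in R$ we have $\langle x_{jk}(s)\xi,\xi\rangle=\langle x_{jk}(s)x_{ik}(rs)\xi,\xi\rangle$. Averaging over $r$ gives
\[
|\langle x_{jk}(s)\xi,\xi\rangle|\leq\mu\{\lambda\mid\lambda(Rs)=1\}.
\]
For $\lambda\neq1$, the elements $s$ with $\lambda(Rs)=1$ form a proper left ideal, which has infinite index. Now average over finite additive subgroups exhausting $R$ and use dominated convergence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:group}(2)]
\emph{Step 1: reduction.} Let $\Gamma_1$ be generated by $x_{1\mu}(R)$, $x_{\mu\mu'}(R)$ and $x_{\mu j}(R)$, for $\mu,\mu'\in\{2,3,4\}$ and $j\in J$. The groups $x_{1j}(R)$ are central in $\Gamma_1$. For $S\subset J$, let $G_S$ be generated by the $x_{jk}(R)$ with $j\in J\setminus S$ and $k\in J$. The group $G_\emptyset$ normalizes $\Gamma_1$. Put $\Gamma_0=\Gamma_1G_\emptyset$.

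The groups $\Gamma_0$, $\Gamma_1$ and $G_{\{5\}}$ have property (T). Indeed, each is a product of root subgroups and of images of groups $\St_k(R)$ with $k\geq3$. By the commutator relations, its elements are products of bounded length of elements of these images and of finitely many $x_{ij}(1)$.

Suppose that $\pi$ is a nontrivial approximate representation of $\Gamma$. The elements $r$ with $\pi(x_{ij}(r))=1$ form a proper ideal independent of $i,j$. So $\pi$ is faithful on $K=x_{15}(\F_q)$. In a high tensor power of $\pi\oplus1$, the average of $K$ has trace at most $1/100$.

Lemma \ref{L:irred} gives an approximate representation of $\Gamma_0$, again denoted $\pi$, with
\[
\pi(\Gamma_0)'\cap\M=\C,\qquad\pi(K)\neq1 .
\]

\emph{Step 2: independence.} Let $\mathcal N=\pi(\Gamma_1)'\cap\M$, and let $\A$ be its centre. We regard $\A$ as an algebra of random variables. It contains the $\pi(x_{1j}(r))$, and $G_\emptyset$ acts on it with fixed algebra $\C$. Let $\A_S$ be the fixed algebra of $G_S$.

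If $|S\cap S'|\leq1$, then $\A_S$ and $\A_{S'}$ are conditionally independent over $\A_{S\cap S'}$. To see this, take the pairs $(j,k)$ of a directed cycle through $J\setminus(S\cap S')$. If $S\cap S'\neq\emptyset$, add one pair leading into it. The corresponding root subgroups generate $G_{S\cap S'}$, and each lies in $G_S$ or in $G_{S'}$. By Lemma \ref{L:commute} their projections commute. So their product is the conditional expectation $\mathbb E$ onto $\A_{S\cap S'}$, and $\tau(ff')=\tau(\mathbb E(f)f')$ for $f\in\A_S$ and $f'\in\A_{S'}$.

The group $\SL_5(\F_2)$ acts on $\F_2^J$, with $x_{jk}(1)$ sending the basis vector $v_j$ to $v_j+v_k$. The stabilizer of the span of $S$ normalizes $G_S$. By transport we get an algebra $\A_\Sigma$ for every subspace $\Sigma\subset\F_2^J$. The independence statement holds for any two subspaces meeting in dimension at most one.

\emph{Step 3: self-correction.} A $\pm1$-valued $u\in\A_{\{5\}}$ has translates $u_v\in\A_{\langle v\rangle}$ for $v\neq0$. Let $\eta$ be the probability that $u_vu_w\neq u_{v+w}$, where $v,w$ are independent. Call $u$ \emph{linear} if $\eta=0$. We claim that if $\eta<1/10$, then $u$ agrees with a linear element with probability at least $1-3\eta$.

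Let $m_v$ be the conditional expectation of $u_{v+w}u_w$ onto $\A_{\langle v\rangle}$. It does not depend on $w$. For independent $v,w,w'$, Step 2 shows that $m_v^2$ is the conditional expectation of
\[
(u_{v+w}u_{v+w'}u_{w+w'})(u_wu_{w'}u_{w+w'}).
\]
Each bracket is independent of $\A_{\langle v\rangle}$ and equals $-1$ with probability $\eta$. Hence $m_v^2\geq1-4\eta$ everywhere. So $\tilde u_v=\operatorname{sign}m_v$ differs from $u_{v+w}u_w$ with conditional probability at most $2\eta$.

Now condition on $\A_{\langle v,v'\rangle}$, with $v,v',w$ independent. By Step 2, each of the equalities
\[
\tilde u_v=u_{v+w}u_w,\qquad\tilde u_{v'}=u_{v+v'+w}u_{v+w},\qquad\tilde u_{v+v'}=u_{v+v'+w}u_w
\]
fails with conditional probability at most $2\eta$. The event $\tilde u_v\tilde u_{v'}\neq\tilde u_{v+v'}$ belongs to $\A_{\langle v,v'\rangle}$ and has conditional probability at most $6\eta<1$. So it is null, and the claim follows.

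If $u$ and $u'$ are linear, then so is $uu'$, and independence gives $\tau(uu')=\tau(uu')^2$. Distinct linear elements are therefore at $L^2$-distance $\sqrt2$.

\emph{Step 4: finite sets.} There are sets $Y_n$ of self-adjoint unitary matrices whose ultraproduct contains all linear elements and lies within distance $1/10$ of them. To construct them, let $N_n$ be the set of contractions which nearly commute with lifts of the generators of $\Gamma_1$. By property (T), its ultraproduct contains the unit ball of $\mathcal N$ and lies as close to it as we wish.

Let $Y_n$ consist of the self-adjoint unitaries which nearly commute with all of $N_n$ and with the generators of $\Gamma_1$ and $G_{\{5\}}$, and which nearly satisfy the identity of Step 3. The tolerances are small constants, large enough to admit all linear elements.

An element of the ultraproduct of the $Y_n$ is close to $\mathcal N$ and to $\pi(G_{\{5\}})'$, by property (T). It is close to $\mathcal N'$, by averaging over the unitaries of $\mathcal N$. Project it successively to $\mathcal N$, $\mathcal N'$ and $\pi(G_{\{5\}})'$, and take the sign. The result is a nearby element to which Step 3 applies. This proves the assertion.

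For $\omega$-almost all $n$, any two elements of $Y_n$ are at distance $<1/4$ or $>1$. By compactness, $Y_n$ falls into a finite set $\overline Y_n$ of clusters. The ultraproduct of the $\overline Y_n$ is the set of linear elements.

The $d_a$ normalize all root subgroups and commute with $\SL_5(\F_2)$, so they permute the linear elements. Conjugation by their lifts therefore induces permutations of $\overline Y_n$ for almost all $n$. These satisfy the finitely many relators of $\Lambda$, so they are trivial.

Thus the linear element $\pi(x_{15}(1))$ is fixed by the $d_a$, which means $\pi(x_{15}(g_a-1))=1$. Taking commutators with $x_{56}(R)$ and $x_{65}(1)$, and using $1\in\sum(g_a-1)R$, we get $\pi(x_{15}(R))=1$. This contradicts $\pi(K)\neq1$.
\end{proof}

\section{The quiver of a Steinberg group}\label{S:quiver}

We now construct a quiver with relations whose semistable representations, on one ray of dimension vectors, detect the representations of $\Gamma$.

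\subsection{A Garland inequality}

Consider data $N=(V,M_i,\varphi_i)$, where $M_i$ is a $K_i$-module and $\varphi_i:V\to M_i$ is linear, for $i=1,2,3$. The $K_i$ are elementary abelian $2$-groups. So these data are the representations of a star-shaped quiver whose sinks are the characters of the $K_i$. Put $v=\dim V$, $m=\sum\dim M_i$ and $s=m/v$.

Let $T_{ij}(N)$ be the quotient of $\operatorname{Ind}_{K_i}^{G_{ij}}M_i\oplus\operatorname{Ind}_{K_j}^{G_{ij}}M_j$ by the submodule generated by all $\varphi_i(x)-\varphi_j(x)$. Write $E_i$ for the average over $K_i$ acting by conjugation, and $\|\cdot\|$ for the Hilbert--Schmidt norm.

If $N$ is stable for the weight $sv-m$, then by \cite{king}, Proposition 6.5, there are Hermitian metrics, $K_i$-invariant on $M_i$, with
\[
\sum_i\varphi_i^*\varphi_i=s,\qquad E_i(\varphi_i\varphi_i^*)=1 .
\]
Put $\delta_i=\|\varphi_i\varphi_i^*-1\|$ and $D=\sum\delta_i^2$.

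\begin{lemma}\label{L:garland}
If $N$ is stable and $s\leq4$, then
\[
\sum_{i<j}\dim T_{ij}(N)\leq\tfrac12s(s-1)v-\tfrac14D .
\]
\end{lemma}

\begin{proof}
Let $e_i,e_j,e$ be the averaging idempotents of $K_i,K_j,G_{ij}$, and put $\lambda=q^{-1/2}$. As in \cite{ej}, $e_ie_j-e$ has operator norm at most $\lambda$ in every irreducible representation. Indeed, it vanishes if the commutator subgroup acts trivially. Otherwise $e=0$. Assuming $K_j\cong\F_q$, the $K_j$-translates of a $K_i$-fixed vector then have $q$ distinct $K_i$-characters, so they are orthogonal.

In the regular representation, this bound shows that all coefficients of $(e_ie_j)^{146}$ are at most $2/|G_{ij}|$.

Let $T=T_{ij}(N)$, with its maps $\psi_i:M_i\to T$ and $\psi=\psi_i\varphi_i=\psi_j\varphi_j$. As in \cite{lz}, we apply the above estimates to the conjugation action on $\operatorname{End}T$. Since $\psi(V)$ generates $T$, there is an invariant metric for which $\rho=\psi\psi^*$ has $G_{ij}$-average $1$.

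Put $\rho_i=E_i\rho=\psi_i\psi_i^*$. Then $\rho\leq4E_i\rho$, and likewise for $j$. Iterating gives $\rho\leq16^{146}(E_iE_j)^{146}\rho\leq b$. Hence $\rho_i\leq b$, and
\[
\|\rho-\rho_i\|=\|\psi_i(\varphi_i\varphi_i^*-1)\psi_i^*\|\leq b\delta_i .
\]
The number $\alpha=\langle\rho_i-1,\rho_j-1\rangle$ satisfies
\[
\alpha\leq\lambda\|\rho_i-1\|\,\|\rho_j-1\|\leq\tfrac\lambda2\big(\|\rho_i-\rho_j\|^2+2\alpha\big).
\]
Therefore $\alpha\leq2\lambda b^2(\delta_i^2+\delta_j^2)\leq(\delta_i^2+\delta_j^2)/8$.

Put $A_i=\varphi_i^*\varphi_i$. Then
\[
2\dim T=2\tr(\varphi_i\varphi_j^*\psi_j^*\psi_i)\leq\tr(A_iA_j)+\tr(\rho_i\rho_j)=\tr(A_iA_j)+\dim T+\alpha .
\]
Finally, $\tr A_i^2=\dim M_i+\delta_i^2$ gives $\sum_{i<j}\tr(A_iA_j)=\frac12(s^2v-sv-D)$. Summing over the three pairs finishes the proof.
\end{proof}

\subsection{Imposing the relators}

Let $w_1,\dots,w_t$ be the nonempty initial segments of the relators of $\Gamma$. We build a space $F(N)$ with maps $\iota_w:V\to F(N)$, starting from $V$ and $\iota_\emptyset=\mathrm{id}$. For a segment $w=w'k$ with $k\in K_i$, adjoin a copy $j_w$ of $M_i$ subject to $j_w\varphi_i=\iota_{w'}$, and put $\iota_w=j_wk\varphi_i$. At the end, impose $\iota_w=\iota_\emptyset$ for each relator $w$.

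Each step adds at most $\dim\operatorname{coker}\varphi_i\leq D$ to the dimension. Put
\[
T(N)=\Big(\bigoplus_{i<j}T_{ij}(N)\Big)^{\oplus4(t+1)}\oplus F(N),\qquad n_0=12(t+1)+1 .
\]
For stable $N$ with $s\leq4$, Lemma \ref{L:garland} gives
\begin{equation}\label{E:T}
\dim T(N)\leq\big(2(t+1)s(s-1)+1\big)v-D .
\end{equation}

The functor $T$ is right exact and defined over $\Q$. So the triples $(N,U,T(N)\to U)$ are the modules over a computable algebra $A$ as in Proposition \ref{P:conf}, with one additional sink. Define
\[
\theta=(3v-m)+(n_0v-\dim U).
\]
Let $d$ be the dimension vector with $v=|K_1|$, each $M_i$ free of dimension $v$, and $\dim U=n_0v$.

\begin{proposition}\label{P:quiver}\leavevmode
\begin{enumerate}
\item An irreducible representation of $\Gamma$ which is free over each $K_i$ yields a $\theta$-stable module of dimension vector proportional to $d$.
\item A nonzero $\theta$-semistable module in $\Vect$ of dimension vector proportional to $d$ yields a nontrivial approximate representation of $\Gamma$.
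\end{enumerate}
\end{proposition}

\begin{proof}
(1) Take $M_i=V$ and $\varphi_i=\mathrm{id}$. The maps $\psi$ and $\iota_\emptyset$ are isomorphisms, so we can take $U=T(N)=V^{n_0}$. A submodule satisfies $M_i'\supset V'$ and $U'\supset V'^{\,n_0}$. Hence it has $\theta\leq0$, with equality only if it comes from a subrepresentation.

(2) Lift $N$ to a sequence of representations of the star-shaped quiver. Refine their Harder--Narasimhan filtrations to filtrations with stable factors. The factors with $s<3$ form a subrepresentation $N'$. By \eqref{E:T} and right exactness, $\dim T(N')\leq n_0v'$. Semistability, applied to the submodule generated by $N'$, gives $3v'-m'=o(r)$.

Since also $3v-m=o(r)$, the sum of $|3v-m|$ over all stable factors is $o(r)$. In particular, the factors with $s>4$ have total dimension $o(r)$.

Semistability also forces $\dim T(N)\geq n_0v-o(r)$. By right exactness, this persists when we replace $N$ by the orthogonal sum of its factors with $s\leq4$. After doing so, \eqref{E:T} and Lemma \ref{L:garland} give
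\[
D=o(r),\qquad\dim F(N)\geq v-o(r).
\]
Since $\dim M_i=v+o(r)$, the bounded operators $a_k=\varphi_i^*k\varphi_i$, $k\in K_i$, define an approximate representation of $K_1*K_2*K_3$. It has the regular character on each $K_i$.

It remains to check the relators. Put $a_k'=\varphi_i^\dagger k\varphi_i$, where $\varphi_i^\dagger$ is the pseudoinverse. Up to rank $o(r)$ we have $\iota_w=\iota_\emptyset a'_w$, and $\iota_\emptyset$ is an isomorphism. So $a_w'-1$ has rank $o(r)$ for each relator $w$.

Each $a_k'-a_k$ is the sum of an operator of rank $o(r)$ and one of operator norm $o(1)$. The same then holds for $a_w-1$. As $a_w$ is bounded, $a_w=1$ in $\M$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{T:reduction}]
From $\Lambda$ we compute in turn $\Gamma$, $(A,\theta,d)$, $(P,w,\kappa)$ and the surfaces. If $\Lambda$ has a nontrivial finite quotient, apply part (1) of Propositions \ref{P:group}, \ref{P:quiver}, \ref{P:conf} and of Theorem \ref{T:surf}, in this order.

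Suppose that $\delta^-_{H_L}(\nu_L)\leq c_L$ for infinitely many $L$. Part (2) of Theorem \ref{T:surf} and of Propositions \ref{P:conf} and \ref{P:quiver} yields a nontrivial approximate representation of $\Gamma$. By Proposition \ref{P:group}(2), $\Lambda$ has a nontrivial finite quotient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Having a nontrivial finite quotient is recursively enumerable and, by \cite{bw}, undecidable. Perfectness is decidable, and a finitely presented group which is not perfect has such a quotient. So the perfect presentations without such a quotient are not recursively enumerable.

By Theorem \ref{T:reduction}, these are exactly the presentations for which $\delta_{H_L}(\nu_L)>c_L$ for some $L$, in any version of the function. They are also exactly those for which some $X_L$ has no Gieseker semistable sheaf of slope $\nu_L$ and discriminant $c_L$. Each of the procedures excluded in the theorem would enumerate them.
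\end{proof}

\appendix

\section{Irreducible approximate representations}

This appendix is independent of the other sections. It proves a matrix analogue of Kun's decomposition into expanders (\cite{kun}).

\begin{lemma}\label{L:irred}
Let $\Gamma_0$ have property (T), and let $K$ be a finite subgroup. Suppose that the average of $K$ has trace at most $1/100$ in some approximate representation. Then there is an approximate representation $\pi$ with $\pi(\Gamma_0)'\cap\M=\C$ and $\pi(K)\neq1$.
\end{lemma}

\begin{proof}
Lift a finite generating set to unitaries $u_s$ of size $r$, and lift the average of $K$ to a matrix $E\geq0$. Traces and Hilbert--Schmidt norms are unnormalized. Put $\partial(x)=\sum_s\|[u_s,x]\|^2$.

Enumerate the words $w_1,w_2,\dots$ which are trivial in $\Gamma_0$, and put $D=\sum2^{-i}|u_{w_i}-1|^2$. Choose positive $\delta\to0$ with $\tr D=o(\delta r)$. Call a projection $e\neq0$ \emph{good} if
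\[
\tr(eD)\leq\delta\tr e,\qquad\partial(e)\leq\epsilon_0\tr e,
\]
where $\epsilon_0>0$ is small in terms of the Kazhdan constant.

We use Connes' inequality (\cite{connes}) for $y\geq0$ and unitary $u$:
\begin{equation}\label{E:connes}
\int_0^\infty\|[u,1_{(\lambda,\infty)}(y^2)]\|^2\,d\lambda\leq2\|y\|\,\|[u,y]\| .
\end{equation}
In an eigenbasis of $y$ the left side is $\sum|u_{ij}|^2|y_i^2-y_j^2|$, so this is Cauchy--Schwarz.

\emph{Step 1: improving projections.} Every good $e$ admits a projection $p$ with
\[
\|p-e\|^2\leq10^{-4}\tr e,\qquad\partial(p)=o(\tr e),
\]
uniformly in $e$. It suffices to prove this for an arbitrary sequence of good projections.

Form the Hilbert space ultraproduct of the matrix spaces with norms $\|\cdot\|/\sqrt{\tr e}$. The vector $e$ is fixed under conjugation by every $u_{w_i}$, so $\Gamma_0$ acts on the closed span of its orbit. By property (T), the closed convex hull of the orbit contains an invariant vector close to $e$. It is represented by matrices $0\leq y\leq1$ with $\|y-e\|^2\leq10^{-5}\tr e$ and $\partial(y)=o(\tr e)$.

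For $\frac13\leq\lambda\leq\frac23$, the projection $p=1_{(\lambda,1]}(y)$ satisfies $\|p-e\|\leq3\|y-e\|$. By \eqref{E:connes}, one of these projections is as required.

\emph{Step 2: a greedy process.} We define positive matrices $H_t$ with inverses $G_t$, starting from $H_0=1$. At an integer time $k$, call $e$ \emph{admissible} if it is good and $\tr(eG_k)\geq\frac1{10}\tr e$. If there is none, stop. Otherwise choose an admissible $e_k$ of least trace, let $p_k$ be given by Step 1, and put
\[
H_t=H_k+(t-k)p_k,\qquad\xi_t=G_tp_k\qquad(k\leq t\leq k+1).
\]
Then $\dot G_t=-\xi_t\xi_t^*$, so $\int\xi_t\xi_t^*\,dt\leq1$.

From $G_t\geq G_k/2$ we get $\tr(p_kG_t)\geq\tr p_k/30$, and hence $\|\xi_t\|^2\geq\tr p_k/900$. Thus $\sum\tr p_k\leq900r$, and the process stops at some time $T$. The identity is good, so $\tr G_T<r/10$. Therefore
\[
\int_0^T\tr(\xi_t\xi_t^*G_t)\,dt=\tfrac12(r-\tr G_T^2)\geq\tfrac9{20}r .
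\]

\emph{Step 3: the $\xi_t$ are nearly invariant.} Let a prime denote conjugation by one $u_s$, and write $p=p_k$. The function
\[
\Psi=2\log\det\tfrac12(H+H')-\log\det H-\log\det H'
\]
is nonnegative and vanishes at $t=0$. For $\bar G=2(H+H')^{-1}$ we have
\[
G+G'-2\bar G=(G-G')(G+G')^{-1}(G-G')\geq\tfrac12(G-G')^2 .
\]
Hence
\begin{align*}
\dot\Psi&=-\tr\big(p(G+G'-2\bar G)\big)+\tr\big((\bar G-G')(p'-p)\big)\\
&\leq-\tfrac12\|(G-G')p\|^2+\sqrt{2\tr p}\,\|p-p'\| .
\end{align*}
The integral of the last term is $o(r)$ by Steps 1 and 2. Since $\xi-\xi'=(G-G')p+G'(p-p')$, we obtain $\int\partial(\xi_t)\,dt=o(r)$. By the inequality $\||a|-|a'|\|\leq\sqrt2\|a-a'\|$ of \cite{ay}, the same holds for $(\xi_t\xi_t^*)^{1/2}$.

\emph{Step 4: choosing a piece.} Put $Q=1_{(\lambda,\infty)}(\xi_t\xi_t^*)$, so that $\int_0^\infty Q\,d\lambda=\xi_t\xi_t^*$. By the preceding steps and \eqref{E:connes}, if $C\to\infty$ slowly enough, then
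\[
\tr(QG_t)-\tfrac14\tr Q-2\tr(QE)-C\big(\partial(Q)+\tr(QD)/\delta\big)
\]
has positive integral over $(t,\lambda)$. Choose $(t,\lambda)$ where it is positive, with $k\leq t<k+1$. Then
\[
\tr(QG_k)>\tfrac14\tr Q,\quad\tr(QE)<\tfrac38\tr Q,\quad\partial(Q)=o(\tr Q),\quad\tr(QD)=o(\delta\tr Q).
\]
Also $\tr Q\leq\tr p_k\leq1.001\tr e_k$. Compression to $Q$ defines an approximate representation of $\Gamma_0$.

Its commutant has no projection of normalized trace in $[\frac13,\frac23]$. Otherwise lift such a projection to $f\leq Q$. Both $f$ and $Q-f$ are good, and one of them is admissible at time $k$. Its trace is less than $\tr e_k$, a contradiction.

A maximal abelian subalgebra of the commutant therefore has an atom of trace $>\frac23$. This atom is a minimal projection of the commutant. After compressing to it, the commutant is $\C$, and the average of $K$ has trace at most $\frac38\cdot\frac32<1$.
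\end{proof}

\end{document}
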